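\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mV}{\mathcal V}
\newcommand{\mC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dom}{\mathsf D}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\divv}{div}

\title[Square roots of Dirichlet to Neumann maps]{On the Kato square root problem for Dirichlet to Neumann maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Dirichlet to Neumann map of every divergence form elliptic system with bounded measurable complex coefficients has Kato's square root property. This holds on Lipschitz and chord-arc domains, and on many domains with fractal boundary. For real equations, the power of order $\alpha\in(0,1)$ of this map is comparable in $L^p$, $1<p<\infty$, to the same power for the Laplacian whenever $\alpha\le\min(1/2,1/p)$, and this range is optimal. No kernel estimate is used: we prove instead that an $L^2$ inequality between two Markov generators always persists in $L^p$ for $1<p<2$.
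\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to settle Kato's square root problem for the Dirichlet to Neumann map of a system $\divv A\nabla u=0$ when nothing is assumed on $A$ beyond boundedness and ellipticity. For real equations, we also find the exact range of the corresponding $L^p$ estimates.

To fix ideas, let $\Omega$ be a bounded Lipschitz domain with connected boundary $\Gamma$. The Dirichlet to Neumann map $\Lambda_A$ sends the boundary values of a solution to its conormal derivative. It is the operator on $L^2(\Gamma)$ associated with a closed sectorial form whose domain is $H^{1/2}(\Gamma)$. Kato's question \cite{K} is whether the square root of an operator defined by such a form has the same domain as the form. This is false in general \cite{Mc1} and true for $-\divv A\nabla$ on $\R^N$ \cite{AHLMT}. See \cite{Hd} for a recent nonlocal case and an account of the other known ones.

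For $\Lambda_A$ the answer is immediate when $A$ is hermitian. Agranovich and Selitskii \cite{AS} gave a positive answer under smoothness assumptions on $A$, and much is known about the action of $\Lambda_A$ on Sobolev spaces when $A$ does not depend on a transversal variable (see \cite{AA} and its references). We prove that
$$
\|\Lambda_A^{1/2}f\|_2\approx\|f\|_{\dot H^{1/2}(\Gamma)}
$$
for all elliptic systems, with constants independent of the number of equations (Theorem \ref{thm:kato}). The proof covers uniform domains with Ahlfors regular boundary, as well as bounded NTA domains equipped with harmonic measure. Its main step is that the solution of a Robin problem concentrates its energy at one distance from the boundary, with power decay on both sides.

We then turn to real equations and to the family of estimates
\begin{equation}\label{eq:family}
\|\Lambda_A^{\alpha}f\|_p\approx\|(-\Delta_\Gamma)^{\alpha/2}f\|_p,\qquad 1<p<\infty .
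\end{equation}
For $\alpha=1$ these are the Rellich inequalities, which require some structure from $A$. Elliptic measure can be singular \cite{CFK}, and one of the two inequalities can fail for every $p$ even for transversally independent coefficients \cite{Mo}. We show that \eqref{eq:family} holds for every real $A$, with constants that depend on $A$ only through its ellipticity, provided
$$
0<\alpha\le\min(1/2,1/p),
$$
and that this statement is false for every other $\alpha<1$, already on the disc (Theorems \ref{thm:Lp} and \ref{thm:sharp}). The Kato estimate is thus the corner of the admissible region.

One usually passes from $L^2$ to $L^p$ through heat kernel bounds or off-diagonal estimates, as in \cite{AT} for $-\divv A\nabla$. Those obtained for $\Lambda_A$ in \cite{BO,EO} need H\"older continuous coefficients. We replace them by an extrapolation lemma for positive contractions on an arbitrary measure space, which may have other uses.

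\section{Notation}\label{sec:not}

Let $\Omega\subset\R^N$, $N\ge2$, be a domain, $\Gamma$ a nonempty closed subset of $\overline\Omega$, and $\mu$ a Radon measure with support $\Gamma$. The main case is $\Gamma=\partial\Omega$. Set $\delta(X)=\operatorname{dist}(X,\Gamma)$ and $D=2\operatorname{diam}\Omega\in(0,\infty]$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$, $(\cdot,\cdot)$ for the inner product of $L^2(\mu)$, and $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$. The space $\dot H^1(\Omega)$ consists of the $u\in H^1_{loc}(\Omega)$ with $\nabla u\in L^2(\Omega)$. Constants are not factored out.

A \emph{ball} is an open ball $B=B(x,r)$ with $x\in\Gamma$ and finite radius $r\le D$. We let $u_B$ be the mean of $u$ on $B\cap\Omega$ and put
$$
\tau(B)=r^{2-N}\mu(B).
$$
We assume that there are $C_0,\kappa\ge1$, $q\in[1,2)$ and $\sigma,\beta,\gamma>0$ such that the following holds for all balls and all $\rho\in(0,1]$.
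\begin{itemize}
\item[(H1)] $|B\cap\Omega|\ge C_0^{-1}r^N$, and each $u\in\dot H^1(\Omega)$ lies in $L^2(B\cap\Omega)$ with
$$
\Big(r^{-N}\int_{B\cap\Omega}|u-u_B|^2\Big)^{1/2}\le C_0\,r\Big(r^{-N}\int_{\kappa B\cap\Omega}|\nabla u|^q\Big)^{1/q}.
$$
\item[(H2)] $|\{X\in B\cap\Omega:\delta(X)\le\rho r\}|\le C_0\rho^\sigma r^N$.
\item[(H3)] $C_0^{-1}\rho^\gamma\le\tau(\rho B)/\tau(B)\le C_0\rho^\beta$.
\end{itemize}
When $D<\infty$, balls of radius $D$ contain $\overline\Omega$. Hence these conditions persist for radii up to any fixed multiple of $D$, and we use such radii without comment. Increasing $q$, we may suppose $q>2-\beta$. As $q\le2$, Minkowski's inequality extends (H1) to $\C^m$-valued functions with the same constant.

\begin{rem}\label{rem:examples}
Condition (H1) holds on uniform domains \cite{BS,HK}. Condition (H2) holds when $\Gamma$ is porous, in particular when it lies in the boundary of a uniform domain. If $\mu(B)\approx r^d$ with $N-2<d<N$, then (H2) and (H3) hold. So we cover bounded Lipschitz and chord-arc domains and domains above Lipschitz graphs with surface measure, and the von Koch snowflake with Hausdorff measure.

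Harmonic measure on a bounded NTA domain satisfies (H3) as well. Indeed, for small balls $\tau(B)$ is comparable to the Green function at a corkscrew point of $B$, which decays like a power \cite{JK2}. In that setting $\tau$ is the scale function used in \cite{KM} for symmetric boundary processes.
\end{rem}

Functions take their values in $\C^m$. The coefficients $A\in L^\infty(\Omega;\mathcal L(\C^{Nm}))$ define the form $\fa(u,v)=\int_\Omega A\nabla u\cdot\overline{\nabla v}$. They are called \emph{elliptic} if, for some $\lambda>0$,
\begin{equation}\label{eq:ell}
\re\fa(u,u)\ge\lambda\|\nabla u\|_\Omega^2,\qquad u\in\dot H^1(\Omega).
\end{equation}
Unless we say otherwise, implicit constants depend only on $N$, the constants in (H1)--(H3), $\lambda$, $\|A\|_\infty$ and the exponents $\alpha,p$. They do not depend on $m$.

Finally, let $S$ be a maximal accretive operator on $L^2(\mu)$, $R_t=(1+tS)^{-1}$ and $0<\alpha<1$. We use the following facts \cite{Mc2,Ha}. Both $R_t$ and $1-R_t=tSR_t$ are contractions. One has
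\begin{equation}\label{eq:quad}
\|S^\alpha f\|_2^2\approx\int_0^\infty t^{-2\alpha}\|(1-R_t)f\|_2^2\,\frac{dt}t,
\end{equation}
with constants depending only on $\alpha$, and the integral is finite exactly when $f\in\dom(S^\alpha)$. For $f\in\dom(S)$,
\begin{equation}\label{eq:bal}
S^\alpha f=\frac{\sin\pi\alpha}{\pi}\int_0^\infty t^{-\alpha}(1-R_t)f\,\frac{dt}t .
\end{equation}

\section{Traces and energy solutions}

By (H3), $\mu$ is doubling. Consequently, if $B,B'$ have radii $r,r'$ with $r'\le Mr$ and their centres are at distance at most $Mr$, then
\begin{equation}\label{eq:compare}
(r'/r)^\gamma\lesssim\tau(B')/\tau(B)\lesssim(r'/r)^\beta .
\end{equation}
Here and below, $M\ge 1$ is any fixed number and the constants may depend on it. We measure the distance to $\Gamma$ on the scale given by $\tau$.

\begin{lem}\label{lem:theta}
There is a function $\theta\ge0$ on $\Omega$, locally Lipschitz on $\Omega\setminus\Gamma$ with $|\nabla\theta|\lesssim\theta/\delta$, such that for every ball $B$ of radius $r$,
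\begin{equation}\label{eq:theta}
(\delta/r)^\gamma\lesssim\theta/\tau(B)\lesssim(\delta/r)^\beta\qquad\text{on }MB\cap\Omega .
\end{equation}
\end{lem}

\begin{proof}
Take a Lipschitz function $\varphi$ on $[0,\infty)$ with $1_{[0,2]}\le\varphi\le1_{[0,3]}$. Let $\theta=0$ on $\Gamma\cap\Omega$, and elsewhere
$$
\theta(X)=\delta(X)^{2-N}\int\varphi\Big(\frac{|X-y|}{\delta(X)}\Big)\,d\mu(y).
$$
If $\hat X\in\Gamma$ is nearest to $X$, doubling gives $\theta(X)\approx\tau(B(\hat X,\delta(X)))$ and the gradient bound. Then \eqref{eq:theta} follows from \eqref{eq:compare}.
\end{proof}

Note that $\theta>0$ almost everywhere, by (H2). We say that $u$ has trace $\tr u(y)=c$ at $y\in\Gamma$ if $r^{-N}\int_{B(y,r)\cap\Omega}|u-c|\to0$ as $r\to0$. Traces commute with multiplication by, and composition with, Lipschitz functions.

\begin{lem}\label{lem:trace}
Every $u\in\dot H^1(\Omega)$ has a trace $\mu$-almost everywhere. There is $\eta>0$ such that, with
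$$
W(B)=\int_{3\kappa B\cap\Omega}\Big(\frac{\theta}{\tau(B)}\Big)^\eta|\nabla u|^2,
$$
one has for every ball $B$ of radius $r$
\begin{align}
\int_B|\tr u-u_B|^2\,d\mu&\lesssim\tau(B)\int_{3\kappa B\cap\Omega}|\nabla u|^2,\label{eq:P1}\\
r^{-2}\int_{B\cap\Omega}|u-u_B|^2&\lesssim W(B),\label{eq:P2}\\
r^{-2}\int_{B\cap\Omega}|u|^2&\lesssim W(B)+\tau(B)^{-1}\int_B|\tr u|^2\,d\mu.\label{eq:P3}
\end{align}
\end{lem}

\begin{proof}
Let $l\in\{q,2\}$. For $y\in B\cap\Gamma$ and $j\ge0$, put $r_j=2^{1-j}r$, $B_j=B(y,r_j)$ and $o_j(y)=r_j^{-N}\int_{B_j\cap\Omega}|u-u_{B_j}|$. By (H1),
$$
o_j(y)^l\lesssim r_j^{l-N}\int_{\kappa B_j\cap\Omega}|\nabla u|^l .
$$
For fixed $X$, the set of $y\in B\cap\Gamma$ with $|X-y|<\kappa r_j$ has $\mu$-measure $\lesssim2^{-j(N-2+\beta)}\mu(B)$, by \eqref{eq:compare}. Fubini's theorem gives
$$
\frac1{\mu(B)}\int_Bo_j^l\,d\mu\lesssim2^{-j(l-2+\beta)}r^{l-N}\int_{3\kappa B\cap\Omega}|\nabla u|^l .
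$$
As $l-2+\beta>0$, the series $\sum o_j$ converges $\mu$-almost everywhere on $B$. We have $|u_{B_{j+1}}-u_{B_j}|\lesssim o_j$ and $|u_B-u_{B_0}|\lesssim o_0$. So the trace exists where the series converges, and $|\tr u-u_B|\lesssim\sum o_j$. Therefore
\begin{equation}\label{eq:tracel}
\Big(\frac1{\mu(B)}\int_B|\tr u-u_B|^l\,d\mu\Big)^{1/l}\lesssim r\Big(r^{-N}\int_{3\kappa B\cap\Omega}|\nabla u|^l\Big)^{1/l}.
\end{equation}
For $l=2$ this is \eqref{eq:P1}.

By (H2), the integral of $(\delta/r)^{-\sigma/2}$ over $3\kappa B\cap\Omega$ is $\lesssim r^N$. Let $a=\sigma(2-q)/(2q)$ and $\eta=a/\gamma$. H\"older's inequality and \eqref{eq:theta} yield
$$
r^N\Big(r^{-N}\int_{3\kappa B\cap\Omega}|\nabla u|^q\Big)^{2/q}\lesssim\int_{3\kappa B\cap\Omega}(\delta/r)^a|\nabla u|^2\lesssim W(B).
$$
With (H1) this proves \eqref{eq:P2}. With \eqref{eq:tracel} for $l=q$ it bounds $r^{N-2}|u_B|^2$ by the right-hand side of \eqref{eq:P3}, and \eqref{eq:P3} follows.
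\end{proof}

We define the Dirichlet to Neumann map by the form method, as in \cite{AE}. Let $\mV$ be the space of $u\in\dot H^1(\Omega)$ with $\tr u\in L^2(\mu)$. By \eqref{eq:P1} and \eqref{eq:P3}, it is a Hilbert space for the norm $(\|\nabla u\|_\Omega^2+\|\tr u\|_2^2)^{1/2}$. Set
$$
V=\tr\mV,\qquad[f]=\inf\{\|\nabla u\|_\Omega:u\in\mV,\ \tr u=f\}.
$$
The space $V$ contains the compactly supported Lipschitz functions, so it is dense in $L^2(\mu)$. On the boundary of a Lipschitz domain, $V=H^{1/2}(\Gamma)$ and $[f]\approx\|f\|_{\dot H^{1/2}(\Gamma)}$.

By the Lax--Milgram theorem, each $f\in V$ is the trace of a unique $u_f\in\mV$ with $\fa(u_f,\phi)=0$ for all $\phi\in\mV$ of trace zero, and $\|\nabla u_f\|_\Omega\approx[f]$. We call $u_f$ the \emph{energy solution} with data $f$. The form $(f,g)\mapsto\fa(u_f,u_g)$ is closed and sectorial on $V$, and $\Lambda_A$ is the associated maximal accretive operator. Thus $\Lambda_Af=h$ means
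\begin{equation}\label{eq:weak}
\fa(u_f,\phi)=(h,\tr\phi),\qquad\phi\in\mV .
\end{equation}
In the form, $u_g$ can be replaced by any extension of $g$ in $\mV$, which shows that $\Lambda_A^*=\Lambda_{A^*}$. The operator $\Lambda_I$ is self-adjoint, with $\dom(\Lambda_I^{1/2})=V$ and $\|\Lambda_I^{1/2}f\|_2=[f]$.

We write $R_t^A=(1+t\Lambda_A)^{-1}$. The energy solution $v$ with data $R_t^Ag$ is the unique solution in $\mV$ of the Robin problem
\begin{equation}\label{eq:robin}
t\,\fa(v,\phi)+(\tr v,\tr\phi)=(g,\tr\phi),\qquad\phi\in\mV .
\end{equation}

\section{Localisation of the energy}

If $D=\infty$, set $\tau_\Omega=\infty$. Otherwise let $\tau_\Omega$ be the larger of $D^{2-N}\mu(\Gamma)$ and $\sup\theta$. By \eqref{eq:theta}, $\tau_\Omega\approx\tau(B(x,D))$ for all $x\in\Gamma$ in that case.

\begin{lem}\label{lem:cover}
For $0<s<\tau_\Omega$, the set $\{\theta\le2s\}$ can be covered by countably many balls $B_i$ with $\tau(B_i)\approx s$, in such a way that the balls $6\kappa B_i$ have bounded overlap.
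\end{lem}

\begin{proof}
By (H3), each $x\in\Gamma$ is the centre of a ball $B_x$, of radius $r_x$, with $\tau(B_x)\approx s$. If $MB_x$ meets $MB_y$, then $r_x\approx r_y$ by \eqref{eq:compare}. Choose a maximal disjoint subfamily $(B_{x_i})$.

Let $\theta(X)\le2s$ and let $\hat X\in\Gamma$ be nearest to $X$. Then (H3) gives $\delta(X)\lesssim r_{\hat X}$. As $B_{\hat X}$ meets some $B_{x_i}$, we get $X\in B_i:=CB_{x_i}$ for a suitable constant $C$. The overlap is bounded because the $B_{x_i}$ are disjoint, and those whose dilates share a point have comparable radii.
\end{proof}

The next estimate is the heart of the $L^2$ theory. Its proof is a two-sided form of Widman's hole-filling \cite{W}, with level sets of $\theta$ in place of annuli.

\begin{prop}\label{prop:local}
There is $\ep\in(0,1)$ such that for all $f\in\dom(\Lambda_A)$ and $t>0$,
$$
\int_\Omega\max\Big(\frac\theta t,\frac t\theta\Big)^\ep|\nabla u_f|^2\lesssim t^{-1}\|f\|_2^2+t\|\Lambda_Af\|_2^2 .
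$$
\end{prop}

\begin{proof}
Write $u=u_f$ and $h=\Lambda_Af$, and call $E$ the right-hand side. By \eqref{eq:ell} and \eqref{eq:weak}, $\|\nabla u\|_\Omega^2\lesssim\|h\|_2\|f\|_2\le E$. Put
$$
G(s)=\int_\Omega\min(\theta/s,s/\theta)^\eta|\nabla u|^2 .
$$
We claim that for all $s>0$,
\begin{align}
\int_{\{\theta<s\}}|\nabla u|^2&\lesssim G(s)+s^{1/2}\|h\|_2\|\nabla u\|_\Omega,\label{eq:near}\\
\int_{\{\theta>2s\}}|\nabla u|^2&\lesssim G(s)+s^{-1}\|f\|_2^2.\label{eq:far}
\end{align}
Suppose $s\ge\tau_\Omega$. Then \eqref{eq:far} is trivial, and \eqref{eq:near} follows from \eqref{eq:weak} with $\phi=u-u_B$ and \eqref{eq:P1}, where $B$ has radius $D$. So let $s<\tau_\Omega$, and take the balls $B_i$ of Lemma \ref{lem:cover}, with radii $r_i$. Since $\theta\lesssim s$ on $6\kappa B_i\cap\Omega$,
\begin{equation}\label{eq:sumW}
\sum_i\big(W(B_i)+W(2B_i)\big)\lesssim G(s).
\end{equation}

Let $w=u-c$ with $c$ constant, and let $0\le\chi\le1$ be locally Lipschitz on $\Omega$ with $Z=w\otimes\nabla\chi\in L^2(\Omega)$. With $Y=\nabla(\chi w)$ we have $\fa(u,\chi^2w)=\int_\Omega A(Y-Z)\cdot\overline{(Y+Z)}$. Hence \eqref{eq:ell} gives
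\begin{equation}\label{eq:cacc}
\|\nabla(\chi w)\|_\Omega^2\lesssim\|w\otimes\nabla\chi\|_\Omega^2+|\fa(u,\chi^2w)|.
\end{equation}

First take $c=u_{2B_i}$, and $\chi$ equal to $1$ on $B_i$, supported in $2B_i$, with $|\nabla\chi|\lesssim1/r_i$. By \eqref{eq:cacc}, \eqref{eq:weak}, \eqref{eq:P1} and \eqref{eq:P2},
$$
\int_{B_i\cap\Omega}|\nabla u|^2\lesssim W(2B_i)+s^{1/2}\Big(\int_{2B_i}|h|^2d\mu\Big)^{1/2}\Big(\int_{6\kappa B_i\cap\Omega}|\nabla u|^2\Big)^{1/2}.
$$
Summing over $i$ gives \eqref{eq:near}.

Next take $c=0$ and $\chi=\min((\theta/s-1)^+,1)$. This function vanishes near each point of $\Gamma$. Its gradient is $\lesssim1/\delta$ and is supported where $s\le\theta\le2s$. On the part of $B_i$ where $\theta\ge s$, \eqref{eq:theta} gives $\delta\gtrsim r_i$. By \eqref{eq:P3} and \eqref{eq:sumW},
$$
\|u\otimes\nabla\chi\|_\Omega^2\lesssim\sum_ir_i^{-2}\int_{B_i\cap\Omega}|u|^2\lesssim G(s)+s^{-1}\|f\|_2^2 .
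$$
In particular $\chi^2u\in\mV$, with trace zero, so $\fa(u,\chi^2u)=0$. Now \eqref{eq:cacc} gives \eqref{eq:far}.

Let $\omega=\max(\theta/t,t/\theta)$ and $R\ge1$. We use \eqref{eq:near} with $s=t/R$ and \eqref{eq:far} with $s=tR/2$. For both values, $\min(\theta/s,s/\theta)\le2\min(\omega/R,R/\omega)$. Thus
$$
\int_{\{\omega>R\}}|\nabla u|^2\le C_1\int_\Omega\min(\omega/R,R/\omega)^\eta|\nabla u|^2+C_1R^{-1/2}E .
$$
Let $0<\ep\le\min(1/4,\eta/2)$, $L>1$ and $\omega_L=\min(\omega,L)$. Multiply by $\ep R^{\ep-1}$ and integrate over $1<R<L$. On this interval $R^\ep\le\omega_L^\ep\max(1,R/\omega)^\ep$, so
$$
\int_\Omega(\omega_L^\ep-1)|\nabla u|^2\le\frac{3C_1\ep}{\eta}\int_\Omega\omega_L^\ep|\nabla u|^2+C_1E .
$$
Choose $\ep$ so that also $3C_1\ep/\eta\le1/2$. The integral on the right is finite and can be absorbed. We conclude by letting $L\to\infty$.
\end{proof}

\section{Complex systems}

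\begin{lem}\label{lem:ortho}
Let $A,A'$ be elliptic, and let $\ep$ be an exponent for which Proposition \ref{prop:local} holds for $A^*$ and $A'$. Then for all $s,t>0$,
$$
\|(1-R_s^A)R_t^{A'}\|_{L^2\to L^2}\lesssim\min(1,s/t)^{(1+\ep)/2}.
$$
\end{lem}

\begin{proof}
The operator is a contraction, so we may assume $s\le t$. Take $g,g'$ of norm one in $L^2(\mu)$. Let $u$ be the energy solution for $A'$ with data $R_t^{A'}g'$, and $v$ the one for $A^*$ with data $R_s^{A^*}g$. Proposition \ref{prop:local} gives
$$
\int_\Omega(t/\theta)^\ep|\nabla u|^2\lesssim t^{-1},\qquad\int_\Omega(\theta/s)^\ep|\nabla v|^2\lesssim s^{-1}.
$$
By \eqref{eq:weak} for $A^*$,
$$
((1-R_s^A)R_t^{A'}g',g)=s\,(\tr u,\Lambda_{A^*}R_s^{A^*}g)=s\,\fa(u,v).
$$
By the Cauchy--Schwarz inequality, the modulus of this is $\lesssim s\,(s/t)^{\ep/2}(st)^{-1/2}$.
\end{proof}

\begin{thm}\label{thm:kato}
Assume {\rm(H1)--(H3)} and let $A$ be elliptic. Then $\dom(\Lambda_A^{1/2})=V$ and
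$$
\|\Lambda_A^{1/2}f\|_2\approx[f],\qquad f\in V .
$$
More generally, there is $\ep>0$ such that, for $0<\alpha<(1+\ep)/2$, one has $\dom(\Lambda_A^\alpha)=\dom(\Lambda_I^\alpha)$ and $\|\Lambda_A^\alpha f\|_2\approx\|\Lambda_I^\alpha f\|_2$.
\end{thm}

\begin{proof}
Choose $\ep$ so that Proposition \ref{prop:local} holds for $A$, $A^*$ and $I$. Let $f\in L^2(\mu)$. Differentiating the resolvent gives
$$
R_a^If-R_b^If=\int_a^bR_t^I(1-R_t^I)f\,\frac{dt}t .
$$
Apply $1-R_s^A$ and let $a\to0$, $b\to\infty$. We have $R_a^If\to f$, and $(1-R_s^A)R_b^If\to0$ by Lemma \ref{lem:ortho}. The same lemma then shows that
$$
s^{-\alpha}\|(1-R_s^A)f\|_2\lesssim\int_0^\infty k(s/t)\,t^{-\alpha}\|(1-R_t^I)f\|_2\,\frac{dt}t,
$$
where $k(z)=z^{-\alpha}\min(1,z)^{(1+\ep)/2}$. This kernel is integrable for $dz/z$. Young's inequality and \eqref{eq:quad} give $\dom(\Lambda_I^\alpha)\subset\dom(\Lambda_A^\alpha)$ and $\|\Lambda_A^\alpha f\|_2\lesssim\|\Lambda_I^\alpha f\|_2$. Exchanging $A$ and $I$ gives the converse. The first assertion is the case $\alpha=1/2$.
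\end{proof}

As for $-\divv A\nabla$ (see \cite{AT}), the complex case has a consequence that is not obvious even for real symmetric coefficients.

\begin{cor}
If $A,A'$ are elliptic with the same constants, then
$$
\|\Lambda_A^{1/2}f-\Lambda_{A'}^{1/2}f\|_2\lesssim\|A-A'\|_\infty[f],\qquad f\in V .
$$
\end{cor}

\begin{proof}
The matrices $A_z=A+z(A'-A)$ are uniformly elliptic for $|z|<r_0=\lambda/(2\|A-A'\|_\infty)$. By Theorem \ref{thm:kato}, we may assume $r_0>2$. By \eqref{eq:robin}, the functions
$$
F_n(z)=\frac1\pi\int_{1/n}^nt^{-3/2}(1-R_t^{A_z})f\,dt
$$
are holomorphic in $|z|<r_0$. They equal $\Phi_n(\Lambda_{A_z})\Lambda_{A_z}^{1/2}f$, where the $\Phi_n$ are uniformly bounded on the sector $|\arg\zeta|<3\pi/4$ and tend to $1$ there. By the bounded functional calculus of maximal accretive operators \cite{Mc2}, $\|F_n(z)\|_2\lesssim[f]$ and $F_n(z)\to\Lambda_{A_z}^{1/2}f$. The limit is therefore holomorphic and bounded by $C[f]$. Cauchy's estimate finishes the proof.
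\end{proof}

\begin{rem}
The principle that a small gain of regularity beyond the form domain implies the square root property is well known, and it underlies \cite{AS}. On Lipschitz domains, energy estimates weighted by a small power of $\delta$ go back to Ne\v cas \cite{Ne}. See also \cite{Ba} for Besov data and rough coefficients. We expect that these could be combined with \cite{AS} to give another proof of Theorem \ref{thm:kato} for such domains with surface measure, but we have not found this done.
\end{rem}

\section{The extrapolation lemma}

In this section $\mu$ is any $\sigma$-finite measure and functions are scalar. An operator $P$ on $L^2(\mu)$ is \emph{substochastic} if it preserves positivity and $\|Pf\|_r\le\|f\|_r$ for all $f\in L^2$ and $1\le r\le\infty$. Norms are allowed to be infinite.

The decomposition used in the next proof is the filling scheme of ergodic theory \cite{CO}, and \eqref{eq:hopf} is Hopf's maximal inequality. Obstacle problems of this kind have recently served as a substitute for the Calder\'on--Zygmund decomposition in the study of Riesz transforms \cite{OSS}. There one uses that the gradient is local. Our operators are not, and the observation \eqref{eq:leak} takes the place of locality.

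\begin{lem}\label{lem:key}
Let $P,Q$ be substochastic, and assume $\|(1-Q)f\|_2\le K\|(1-P)f\|_2$ for all $f\in L^2$ and some $K>0$. Then for $1<p<2$,
$$
\|(1-Q)f\|_p\le C_pK\|(1-P)f\|_p,\qquad f\in L^2,
$$
where $C_p$ depends only on $p$.
\end{lem}

\begin{proof}
Let $R$ be substochastic, and let $0\le a\in L^1\cap L^2$ vanish outside a set $E$. Then $(1-R)a$ has nonnegative integral and is nonpositive outside $E$. Hence
\begin{equation}\label{eq:leak}
\int_E(1-R)a\,d\mu\ge0,\qquad\|(1-R)a\|_1\le2\int_E|(1-R)a|\,d\mu .
\end{equation}

Fix $0<\rho<1$ and set $U=(1-Q)(1-\rho P)^{-1}$. Since $(1-\rho)\|f\|_2\le\|(1-\rho P)f\|_2$, we have $\|(1-P)f\|_2\le2\|(1-\rho P)f\|_2$. So $U$ has norm at most $2K$ on $L^2$. We shall prove
\begin{equation}\label{eq:U}
\|Ug\|_p\le C_pK\|g\|_p,\qquad g\in L^2\cap L^p .
\end{equation}
This suffices by Fatou's lemma, because $(1-Q)f-U(1-P)f=(1-\rho)UPf$ tends to $0$ in $L^2$ as $\rho\to1$. By linearity and density, we may assume $0\le g\in L^1\cap L^\infty$.

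For $k\in\Z$, the contraction principle in $L^1\cap L^\infty$ gives a unique solution of
$$
u_k=(g+\rho Pu_k-2^k)^+ .
$$
Iterating from $0$, we see that $0\le u_{k+1}\le u_k\le u:=(1-\rho P)^{-1}g$, and that $u_k=0$ for large $k$. Put $E_k=\{u_k>0\}$, $m_k=\mu(E_k)<\infty$ and
$$
g_k=g-(1-\rho P)u_k=\min(g+\rho Pu_k,2^k).
$$
Then $0\le g_k\le\min(u,2^k)$, and $g_k=2^k$ on $E_k$. The first part of \eqref{eq:leak} gives
\begin{equation}\label{eq:hopf}
2^km_k\le\int_{E_k}g\,d\mu .
\end{equation}
It follows that $2^{k-1}m_k\le\int_{\{g>2^{k-1}\}}g\,d\mu$. As $p>1$, the numbers $c_k=2^{kp}m_k$ satisfy $\sum_kc_k\lesssim\|g\|_p^p$.

Let $a_k=u_k-u_{k+1}$. It is nonnegative and vanishes outside $E_k$. Let
$$
d_k=(1-\rho P)a_k=g_{k+1}-g_k,\qquad b_k=Ud_k=(1-Q)a_k .
$$
We have $\sum_kd_k=g$ in $L^2$, so $\sum_kb_k=Ug$. Since $|d_k|\le2^{k+1}$, \eqref{eq:leak} with $R=\rho P$ gives $\|d_k\|_1\le2^{k+2}m_k$, and thus $\|d_k\|_2\le3\cdot2^km_k^{1/2}$. The $L^2$ bound for $U$, followed by \eqref{eq:leak} with $R=Q$ and the Cauchy--Schwarz inequality, gives
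$$
\|b_k\|_2\le6K2^km_k^{1/2},\qquad\|b_k\|_1\le12K2^km_k .
$$
For $j\in\Z$, apply Chebyshev's inequality in $L^2$ to $\sum_{k\le j}b_k$ and in $L^1$ to $\sum_{k>j}b_k$. We obtain
$$
2^{jp}\mu\{|Ug|>K2^{j+1}\}\lesssim\Big(\sum_{k\le j}2^{(k-j)(1-p/2)}c_k^{1/2}\Big)^2+\sum_{k>j}2^{(j-k)(p-1)}c_k .
$$
Since $1<p<2$, Young's inequality bounds the sum over $j$ by $C\sum_kc_k$. This proves \eqref{eq:U}.
\end{proof}

A \emph{Markov generator} is a maximal accretive operator $S$ on $L^2(\mu)$ such that $(1+tS)^{-1}$ is substochastic for all $t>0$. Equivalently, $e^{-tS}$ is substochastic for all $t>0$. We need three classical facts about such operators. Let $0<a<1$, $\nu>0$ and $1<r<\infty$.
\begin{enumerate}
\item $S^a$ is a Markov generator, since $e^{-tS^a}$ is an average of the $e^{-sS}$ by Bochner subordination.
\item $\|(S+\nu)^af-S^af\|_r\le C_a\nu^a\|f\|_r$ for $f\in\dom(S^a)$ \cite[Section 3.1]{Ha}.
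\item $(S+\nu)^{iy}$ has norm at most $C_re^{2|y|}$ on $L^r$ for $y\in\R$, by transference for positive contraction semigroups \cite{HP}.
\end{enumerate}

\begin{prop}\label{prop:extra}
Let $S,T$ be Markov generators and $0<\alpha_0\le1$. Assume that $\dom(S^a)\subset\dom(T^a)$ and $\|T^af\|_2\lesssim\|S^af\|_2$ for each $a\in(0,\alpha_0)$. If $1<p<\infty$ and $0<\alpha<2\alpha_0\min(1/2,1/p)$, then
$$
\|T^\alpha f\|_p\lesssim\|S^\alpha f\|_p,\qquad f\in\dom(S^\alpha).
$$
\end{prop}

\begin{proof}
Suppose $p<2$. For $h>0$, let $P=(1+hS^\alpha)^{-1}$ and $Q=(1+hT^\alpha)^{-1}$. For $f\in L^2$,
$$
(1-Q)f=(1-Q)(1-P)f+hQT^\alpha Pf,
$$
and $h\|T^\alpha Pf\|_2\lesssim h\|S^\alpha Pf\|_2=\|(1-P)f\|_2$. So Lemma \ref{lem:key} applies with $K$ independent of $h$. For $f\in\dom(S^\alpha)$ it gives
$$
\|QT^\alpha f\|_p\lesssim\|PS^\alpha f\|_p\le\|S^\alpha f\|_p .
$$
Let $h\to0$ and use Fatou's lemma.

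Suppose $p>2$. Choose $a<\alpha_0$ with $\vartheta=\alpha/a<2/p$, and define $r\in(2,\infty)$ by $1/p=\vartheta/2+(1-\vartheta)/r$. For $\nu>0$, consider $U(z)=(T+\nu)^z(S+\nu)^{-z}$ on the strip $0\le\re z\le a$. By (2), (3) and the hypothesis, $U(z)$ has norm at most $Ce^{4|z|}$ on $L^2$ along both edges, and on $L^r$ along $\re z=0$, uniformly in $\nu$. The function $(U(z)g,g')$ is holomorphic, and continuous up to the edges, for $g'\in\dom(T^*)$. By the three lines theorem and density, the same is true for all $g'\in L^2$. Stein's interpolation theorem now bounds $U(\alpha)$ on $L^p$. With (2), we get
$$
\|T^\alpha(S+\nu)^{-\alpha}g\|_p\lesssim\|g\|_p,\qquad g\in L^2\cap L^p .
$$
Take $g=S^\alpha f$, which lies in the closure of the range of $S$. As $\nu\to0$, $S^\alpha(S+\nu)^{-\alpha}g\to g$ in $L^2$. By the hypothesis, $T^\alpha(S+\nu)^{-\alpha}g\to T^\alpha f$ in $L^2$, and Fatou's lemma applies again.
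\end{proof}

\section{Real equations}

We return to the setting of Section \ref{sec:not}, now with $m=1$ and $A$ real. Symmetry is not assumed.

\begin{lem}\label{lem:markov}
$\Lambda_A$ is a Markov generator.
\end{lem}

\begin{proof}
Let $g\in L^2(\mu)$ be real with $g\le c$, where $c\ge0$. The solution $v$ of \eqref{eq:robin} is real, and $\phi=(v-c)^+$ belongs to $\mV$. We have $\fa(v,\phi)=\fa(\phi,\phi)\ge0$, so
$$
\|\tr\phi\|_2^2\le(\tr v-g,\tr\phi)=-t\,\fa(v,\phi)\le0 .
$$
Thus $R_t^Ag\le c$. This shows that $R_t^A$ preserves positivity and contracts the $L^\infty$ norm. The same holds for its adjoint $R_t^{A^*}$, so $R_t^A$ contracts the $L^1$ norm, and all $L^r$ norms by interpolation.
\end{proof}

\begin{thm}\label{thm:Lp}
Assume {\rm(H1)--(H3)}, let $A$ be real and elliptic, and let $\ep$ be as in Theorem \ref{thm:kato}. If $1<p<\infty$ and $0<\alpha<(1+\ep)\min(1/2,1/p)$, then
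$$
\|\Lambda_A^\alpha f\|_p\approx\|\Lambda_I^\alpha f\|_p,\qquad f\in\dom(\Lambda_I^\alpha).
$$
In particular, this holds for every real elliptic $A$ when $\alpha\le\min(1/2,1/p)$, and the square roots are comparable for $1<p<2+2\ep$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:kato} and Lemma \ref{lem:markov}, Proposition \ref{prop:extra} applies to $\Lambda_A$ and $\Lambda_I$, in either order, with $\alpha_0=(1+\ep)/2$.
\end{proof}

\begin{rem}
On the half-space, $\Lambda_I=(-\Delta)^{1/2}$, and the right-hand side is the norm of $\dot H^{\alpha,p}(\R^{N-1})$. On a bounded Lipschitz domain with connected boundary, $\dom(\Lambda_I)=H^1(\Gamma)$ and $\|\Lambda_If\|_2\approx\|(-\Delta_\Gamma)^{1/2}f\|_2$ \cite{JK1,V}. By the Heinz inequality, the powers of order $a\le1$ of these two self-adjoint Markov generators are comparable in $L^2$. Proposition \ref{prop:extra} then turns Theorem \ref{thm:Lp} into \eqref{eq:family}.
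\end{rem}

It remains to see that the range is optimal. Let $\Omega$ be the unit disc of $\C$ and $\Gamma=\T$, with arc length. Let $\mC_K$ be the class of real symmetric $A$ with $K^{-1}I\le A\le KI$ that equal $I$ near $0$ and near $\T$. For $A\in\mC_K$, solutions of the Dirichlet and Robin problems with smooth data are smooth near $\T$, up to the boundary. In particular $C^\infty(\T)\subset\dom(\Lambda_A)$.

\begin{thm}\label{thm:sharp}
Let $1<p<\infty$ and $\min(1/2,1/p)<\alpha<1$. There is $K$ such that no constant $C$ satisfies
\begin{equation}\label{eq:false}
\|\Lambda_I^\alpha f\|_p\le C\|\Lambda_A^\alpha f\|_p\quad\text{for all }A\in\mC_K\text{ and all real }f\in C^\infty(\T).
\end{equation}
\end{thm}

\begin{proof}
Fix $0<k<\alpha-\min(1/2,1/p)$, let $K=1/k$, and assume \eqref{eq:false}. In this proof, implicit constants may depend on the matrices and functions that have been fixed.

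We start with two perturbation estimates. Let $A,A'$ be elliptic, and let $v$ solve \eqref{eq:robin} for $A$. Subtract the two Robin problems and test with the difference of their solutions. This gives
\begin{equation}\label{eq:pert1}
\|R_t^{A'}g-R_t^Ag\|_2\lesssim t^{1/2}\|(A'-A)\nabla v\|_\Omega .
\end{equation}
Next, suppose that $A,A'\in\mC_K$ equal $I$ for $|z|>1-d$. Let $f$ be smooth, with energy solutions $u,u'$. Then $w=u'-u$ satisfies $\|\nabla w\|_\Omega\le K\|(A'-A)\nabla u\|_\Omega$. It is harmonic for $1-d<|z|<1$ and vanishes on $\T$. By Fourier series, $\int_0^{2\pi}|r\partial_rw(re^{i\psi})|^2d\psi$ is smallest at $r=1$ in this annulus. Hence
\begin{equation}\label{eq:pert2}
\|\Lambda_{A'}f-\Lambda_Af\|_2\lesssim d^{-1/2}\|(A'-A)\nabla u\|_\Omega .
\end{equation}

\emph{Step 1: if $p<2$, then \eqref{eq:false} also holds with $p=2$.} The idea is to place copies of one matrix in thinner and thinner boundary layers, where they act independently.

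Fix $A,B\in\mC_K$ and real $f,F\in C^\infty(\T)$. Put $G=\Lambda_B^\alpha F$, $H=\Lambda_I^\alpha F$ and $F_n(z)=F(z^n)$. Let $B_n$ be the pull-back of $B$ under $z\mapsto z^n$. That is, $B_n(z)=O^tB(z^n)O$, where $O$ is the rotation by $\arg z^{n-1}$. If $v$ is an energy solution for $B$, then $v(z^n)$ is one for $B_n$, and
\begin{equation}\label{eq:scale}
\Lambda_{B_n}F_n(z)=n(\Lambda_BF)(z^n),\qquad R_{t/n}^{B_n}F_n(z)=(R_t^BF)(z^n).
\end{equation}
The matrix $B_n-I$ is supported in an annulus $1-c_1/n\le|z|\le1-c_2/n$ with $c_2>0$. So $A_n=A+B_n-I$ belongs to $\mC_K$ for large $n$. We claim that, in $L^2$,
\begin{equation}\label{eq:two}
\Lambda_{A_n}^\alpha f\to\Lambda_A^\alpha f,\qquad n^{-\alpha}\Lambda_{A_n}^\alpha F_n-G(z^n)\to0 .
\end{equation}

For the first limit, compare $A_n$ with $A$. By \eqref{eq:pert1}, $R_t^{A_n}f\to R_t^Af$ for each $t$. The energy solution for $A$ with data $f$ has bounded gradient near $\T$, so \eqref{eq:pert2} with $d=c_2/n$ shows that $\|\Lambda_{A_n}f\|_2$ stays bounded. Thus $\|(1-R_t^{A_n})f\|_2\lesssim\min(1,t)$, and dominated convergence applies in \eqref{eq:bal}.

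For the second limit, compare $A_n$ with $B_n$. Their difference $A-I$ is supported in a disc $|z|\le\rho$ with $\rho<1$. For any $v\in H^1(\Omega)$,
$$
\|(A-I)\nabla[v(z^n)]\|_\Omega^2\lesssim n\int_{|z|\le\rho^n}|\nabla v|^2=o(n).
$$
By \eqref{eq:pert1}, $(R_{t/n}^{A_n}-R_{t/n}^{B_n})F_n\to0$ for each $t$. By \eqref{eq:pert2} and \eqref{eq:scale}, $\|\Lambda_{A_n}F_n\|_2\lesssim n$. Replace $t$ by $t/n$ in \eqref{eq:bal}, and use \eqref{eq:scale} and dominated convergence. This proves \eqref{eq:two}.

We now show by induction on $J\ge0$ that, for all $A\in\mC_K$ and all real smooth $f$,
\begin{equation}\label{eq:tensor}
\Big\|\Lambda_I^\alpha f(z_0)+\sum_{j=1}^JH(z_j)\Big\|_{L^p(\T^{J+1})}\le C\Big\|\Lambda_A^\alpha f(z_0)+\sum_{j=1}^JG(z_j)\Big\|_{L^p(\T^{J+1})},
\end{equation}
with the constant of \eqref{eq:false} and normalised measures. The case $J=0$ is \eqref{eq:false}. Given the case $J$, apply it to $A_n$ and $f+n^{-\alpha}F_n$. Up to an error that tends to $0$ in $L^2$, and hence in $L^p$, the terms in $z_0$ become
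$$
\Lambda_I^\alpha f(z_0)+H(z_0^n)\quad\text{and}\quad\Lambda_A^\alpha f(z_0)+G(z_0^n).
$$
The map $z_0\mapsto z_0^n$ preserves measure, and $(z_0,z_0^n)$ equidistributes in $\T^2$. Approximating these functions in $L^p$ by continuous ones, we may therefore replace $z_0^n$ by a new variable $z_{J+1}$ in the limit $n\to\infty$. This is the case $J+1$.

The functions $G$ and $H$ are real, lie in $L^2$ and have mean zero. Take $f=0$ in \eqref{eq:tensor}, divide by $\sqrt J$ and let $J\to\infty$. The normalised sums are bounded in $L^2$ and $p<2$. So by the central limit theorem their $L^p$ norms converge to those of the limiting Gaussians. We obtain $\|H\|_2\le C\|G\|_2$, which is \eqref{eq:false} for $p=2$.

\emph{Step 2: the case $p\ge2$.} Here $k<\alpha-1/p$, and we use the familiar radial stretching. Let $\Psi$ be a M\"obius map of $\Omega$ onto the upper half-plane, and $\Theta=\Psi|\Psi|^{k-1}$. The pull-back of the Dirichlet integral under $\Theta$ is the form of a real symmetric matrix $A_*$ with eigenvalues $k$ and $1/k$. Choose a real $\varphi\in C_0^\infty((1,2))$ with $\int\varphi=0$ and $\int\varphi(y)\,dy/y\ne0$, and set
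$$
U(\zeta)=-\frac1\pi\int\log|\zeta-y|\,\varphi(y)\,dy .
$$
This is the finite energy harmonic function in the half-plane with Neumann data $\varphi$. It is continuous up to the boundary and tends to $0$ at infinity. On the real line it is smooth, with $U'(0)\ne0$.

Let $f_*$ be the restriction of $U\circ\Theta$ to $\T$. The map $\Theta$ is a diffeomorphism near the arc $\Theta^{-1}([1,2])$. By a change of variables in \eqref{eq:weak}, $f_*\in\dom(\Lambda_{A_*})$ and $\Lambda_{A_*}f_*$ is smooth. So $g=f_*+\Lambda_{A_*}f_*$ is bounded. On the other hand, $f_*$ is not H\"older continuous of any order larger than $k$ at $\Psi^{-1}(0)$.

Let $A_j\in\mC_K$ equal $A_*$ for $1/j<|z|<1-1/j$, and $I$ elsewhere. Take real smooth $g_j\to g$ in $L^p$, and put $f_j=R_1^{A_j}g_j\in C^\infty(\T)$. By \eqref{eq:pert1}, $f_j\to R_1^{A_*}g=f_*$ in $L^2$. By Lemma \ref{lem:markov}, $f_j$ and $\Lambda_{A_j}f_j$ are bounded in $L^p$, and by \eqref{eq:bal} so is $\Lambda_{A_j}^\alpha f_j$. Then \eqref{eq:false} and the Sobolev embedding show that $f_j$ is bounded in $C^{\alpha-1/p}(\T)$. Hence $f_*\in C^{\alpha-1/p}(\T)$, which contradicts $k<\alpha-1/p$.
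\end{proof}

\begin{rem}
The case $p=2$ shows that $\ep$ in Theorem \ref{thm:kato} cannot be chosen independently of the ellipticity constants. So the square root is the highest power for which all elliptic systems have comparable Dirichlet to Neumann maps. Lemma \ref{lem:key} depends on positivity, and we make no claim about $L^p$ estimates for complex coefficients when $p\ne2$.
\end{rem}

\end{document}
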